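# Separation and Quantization of Boundary Vortices under Weak Anchoring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider circle-valued fields weakly anchored to a flat wall, in dimension three and higher. Their phase solves the Peierls–Nabarro equation of crystal dislocations. We prove that, at core size $\varepsilon$, the phase of an equilibrium cannot change by a full period along the wall over a distance less than $c/|\ln\varepsilon|$, where $c$ depends polynomially on the oscillation. No minimality, stability or energy bound is needed. We deduce that, for arbitrary critical points with energy $O(|\ln\varepsilon|)$, the concentrated energy is that of a stationary *integral* varifold. For interior Ginzburg–Landau vortices this quantization is known to fail.

## 1. Introduction

We study the defects that a weakly anchored field forms on the wall of its container, when the field is an arbitrary equilibrium. In the plane, Alama, Bronsard and Galvão-Sousa [ABG] treated the anchoring penalty as a second Ginzburg–Landau potential, with its own core size. A boundary vortex of degree $D$ turns the phase by $2\pi D$ along a half-circle, at a cost quadratic in $D$.

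In higher dimensions these vortices are hypersurfaces of the wall, and the quadratic cost raises a new issue. Two parallel vortices at distance $\varepsilon^\tau$ carry $2+2\tau$ times the energy of one. The *integrality question* asks whether such bundles can occur in equilibrium and spoil the quantization of the energy. For interior vortices they can, as Pigati and Stern showed [PS]. For boundary vortices the question has, to our knowledge, been open. We show that they cannot.

Let $n\ge2$ and $m=n-1$. We write $X=(x,y)\in\mathbb R^n\times[0,\infty)$ and identify $\mathbb R^n$ with the wall $\{y=0\}$. Balls in the wall are denoted by $B_r(a)$, and $B_r^+(a)=\{|X-a|<r,\ y\ge0\}$. Let $W\in C^3(\mathbb R)$ be 1-periodic with exactly two critical points per period, both nondegenerate, the minimum being $W(0)=0$. Define
$$E_\varepsilon(u)=\frac12\int_{B_2^+}|\nabla u|^2\,dX+\frac1\varepsilon\int_{B_2}W(u)\,dx .$$
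Critical points are $C^2$ up to the wall [CS] and solve
$$\Delta u=0\ \text{ in }B_2^+,\qquad \partial_yu=\varepsilon^{-1}W'(u)\ \text{ on }B_2.\tag{1.1}$$
Let $\nu=\varepsilon^{-1}W(u)\,dx$ be the anchoring energy and $e=\frac12|\nabla u|^2dX+\nu$ the total energy, both viewed as measures. Fix $\delta_0>0$ such that $W''>0$ on $[-\delta_0,\delta_0]$. The vortex set is
$$S=\{x:\operatorname{dist}(u(x,0),\mathbb Z)\ge\delta_0\}.$$

**Theorem 1.1.** *Let $u_\varepsilon$ solve (1.1) with*
$$E_\varepsilon(u_\varepsilon)\le C_0|\ln\varepsilon|.\tag{1.2}$$
*Every sequence $\varepsilon\to0$ has a subsequence along which*
$$\frac{e_\varepsilon}{|\ln\varepsilon|}\rightharpoonup\frac1{2\pi}\|V\|+\tfrac12|\nabla h|^2dX,$$
*where $V$ is an $(n-1)$-varifold in $B_2$, and $h$ is harmonic and constant on the wall. Moreover:*

*(a) the measures $\nu_\varepsilon$ are locally uniformly bounded;*

*(b) $V$ is stationary and rectifiable, and $S_\varepsilon\to\operatorname{spt}\|V\|$ locally in Hausdorff distance;*

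*(c) $V$ has integer multiplicity.*

The phases $u_\varepsilon$ are not assumed bounded. The theorem rests on the following pointwise estimate. A single vortex takes the phase from just above one integer to just below the next, so the estimate keeps successive vortices apart.

**Theorem 1.2.** *There is $c=c(n,W)>0$ with the following property. Let $u$ solve (1.1) with $\varepsilon<1/10$, and let $M=1+\operatorname{osc}_{B_2^+}u$. Then*
$$|u(x,0)-u(z,0)|<1\qquad\text{for all }x,z\in B_1\text{ with }|x-z|\le\frac{c}{M^4|\ln\varepsilon|}.$$

By scaling, an entire solution with $\operatorname{osc}_{B_R^+}u=o((R/\ln R)^{1/4})$ oscillates by at most one period on the whole wall. A formal balance of line tension and repulsion suggests that the optimal separation is $|\ln\varepsilon|^{-1/2}$. We do not prove this, and we do not treat curved walls.

**Weak anchoring.** For a field $e^{2\pi iu}$ and anchoring strength $\lambda$, the energy
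$$\frac12\int|\nabla e^{2\pi iu}|^2+\frac\lambda2\int|e^{2\pi iu}-1|^2$$
equals $4\pi^2E_\varepsilon(u)$, with $\varepsilon=1/\lambda$ and $W(s)=(1-\cos2\pi s)/4\pi^2$. The quantum in Theorem 1.1 is then $2\pi\ln\lambda$, the cost of one boundary vortex in [ABG]. For complex-valued fields in higher dimensions, Bauman, Phillips and Wang [BPW] proved rectifiability of the concentration set under weak anchoring.

**Dislocations and boundary reactions.** Problem (1.1) is the local form of the Peierls–Nabarro equation $(-\Delta)^{1/2}U+\varepsilon^{-1}W'(U)=0$. Line-tension $\Gamma$-limits were obtained in [ABS1, ABS2, GM], and planar boundary vortices are analyzed in [Ku, CCK]. Hutchinson and Tonegawa [HT] proved integrality for critical points of the local Allen–Cahn equation. Millot, Sire and Wang [MSW] treated $(-\Delta)^s$ with $s<\frac12$, where the limit is nonlocal. Kumar [K] associates a stationary rectifiable varifold to double-well boundary reactions. With only two wells, the bundles above cannot form.

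**Interior vortices.** Pigati and Stern [PS] proved that the possible densities for interior vortices are exactly $\{1\}\cup[2,\infty)$. Their examples rescale the helical filaments of [DDMR], which repel each other but are held together by winding. Theorem 1.2 shows that no such mechanism exists on the wall.

**Methods.** From [ABG] we take the Pohozaev identity for fields tangent to the boundary, and its use to control the anchoring energy and obtain $\eta$-compactness. In Section 6 the same identity produces the quadratic cost of a vortex.

Theorem 1.2 combines doubling of variables [IL] with the comparison of $u$ and $u+1$ familiar from [Mo]. A localized doubling argument produces an error of order $1/\varepsilon$. We remove it by minimizing over *three* points, and we have not seen this device used for the purpose.

The estimates of Section 4 follow the strategy of [BBO, BOS]. Sections 6 and 7 use Allard's harmonic approximation and constancy arguments [A1, A2], and a choice of centers as in [NV]. The use of the potential term to limit clustering is suggested by [PS].

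Throughout, $L=|\ln\varepsilon|$, $\sigma=1/2\pi$, $\omega_m$ is the volume of the unit ball of $\mathbb R^m$, and $\mathcal P_y$ is the Poisson extension.

## 2. Separating the vortices

We derive Theorem 1.2 from a nonlocal statement that allows a bounded source. Recall that
$$(-\Delta)^{1/2}U(x)=c_n\,\mathrm{p.v.}\!\int\frac{U(x)-U(x+h)}{|h|^{n+1}}\,dh .$$

**Proposition 2.1.** *There is $c_0=c_0(n,W)>0$ such that the following holds. Let $L\ge1$, $\varepsilon<1$, $M\ge1$, and let $U\in L^\infty(\mathbb R^n)\cap C^2(B_1)$ satisfy $\operatorname{osc}_{\mathbb R^n}U\le M$ and*
$$|\nabla U|\le M/\varepsilon,\qquad|(-\Delta)^{1/2}U+\varepsilon^{-1}W'(U)|\le M\quad\text{in }B_1 .$$
*Put $t=c_0/(M^4L)$. Then $|U(x)-U(0)|<1$ for $|x|\le t/100$.*

We argue by contradiction, decreasing $c_0$ finitely many times. Replacing $U$ by $-U$ and $W(s)$ by $W(-s)$ preserves the hypotheses; we call this *reflection*. We may therefore assume that $U(x)-U(0)\ge1$ for some $|x|\le t/100$. Subtracting an integer, we also assume $|U|\le2M$. Let
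$$\mathcal T=\{(x,z)\in\overline B_{1/2}\times\overline B_{1/2}:\ U(x)-U(z)\ge1\}.$$
Reflection exchanges the entries of each pair in $\mathcal T$.

Let $(x_0,z_0)$ minimize $|x-z|+t|z|^2$ over $\mathcal T$, and put $\rho=|x_0-z_0|$. Then $0<\rho\le t/100$, $|z_0|\le1/10$, and
$$|x-z|\ge\rho-t|z-z_0|\qquad\text{for }(x,z)\in\mathcal T.\tag{2.1}$$
In particular,
$$\text{every pair of }\mathcal T\text{ in }B_{10\rho}(z_0)\text{ has }|x-z|>0.99\rho.\tag{2.2}$$

There is also $C_1$ such that, with $\eta=C_1M\varepsilon/\rho$, every $\xi\in B_{1/4}$ has a point $\xi^*$ satisfying
$$|\xi^*-\xi|\le\rho/100,\qquad U(\xi^*)\ge U(\xi),\qquad W'(U(\xi^*))\le\eta.\tag{2.3}$$
To see this, take a bump $0\le\varphi\le1$ supported in $B_{\rho/100}(\xi)$, with $\varphi(\xi)=1$ and $|(-\Delta)^{1/2}\varphi|\le C/\rho$. Let $\xi^*$ be a global maximum point of $U+2M\varphi$, where the half-Laplacian of this function is nonnegative.

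Fix $K=2\cdot10^5$.

**Lemma 2.2.** *Let $(x,z)\in\mathcal T$ with $z\in B_{10\rho}(z_0)$ and $|x-z|\le\rho$. Let $v\in\mathbb R^n$ with $|x-z-v|\ge\rho/3$, and let $G$ be a quadratic polynomial with $|\nabla G(z)|\le Kt$ and $|D^2G|\le Kt/\rho$. Suppose that $(x,z)$ minimizes $|x'-z'-v|+G(z')$ over $(x',z')\in\mathcal T$. Set*
$$\mathbf e=\frac{x-z-v}{|x-z-v|},\qquad\kappa=|\mathbf e-\nabla G(z)|.$$
*Then $U(x)=U(z)+1$, $\kappa\ne1$, and $\operatorname{sign}(1-\kappa)\,W'(U(z))\ge c\eta/c_0$.*

*Proof.* Choose a rotation $O$ with $|O-I|\le Ct$ such that $A=\kappa O$ satisfies $A^T\mathbf e=\mathbf e-\nabla G(z)$. Put $\Lambda=2Kt/\rho$ and $r=\rho/\sqrt{24Kt}\le\sqrt t$, and define
$$\Phi(z+h)=x+Ah-\Lambda|h|^2\mathbf e,\qquad|h|\le r .$$
Then $|D\Phi-I|\le C\sqrt t$.

Let $d=|x-z-v|$ and $k=(A-I)h-\Lambda|h|^2\mathbf e$. We have
$$|d\mathbf e+k|\le d+\mathbf e\cdot k+\frac{|k|^2}{2d},\qquad\mathbf e\cdot k=-\nabla G(z)\cdot h-\Lambda|h|^2 .$$
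Hence the minimized function at $(\Phi(z+h),z+h)$ exceeds its minimum by at most
$$\Big(-\Lambda+\frac{Kt}{2\rho}+\frac{3\Lambda^2r^2}\rho+\frac{Ct^2}\rho\Big)|h|^2=\Big(-\frac\Lambda2+\frac{Ct^2}\rho\Big)|h|^2 .$$
This is negative for $h\ne0$, so that pair is not in $\mathcal T$. Therefore
$$g(h):=1+U(z+h)-U(\Phi(z+h))\ge0\quad\text{on }B_r,$$
and $g(0)=0$ by continuity. We estimate $\int_{B_r}g|h|^{-n-1}$ from both sides.

Let $R=C_2M\rho$, so that $R\le r$ for small $c_0$. On $B_R(z)$ the map $\Phi$ moves points by at most $2\rho$ and has Jacobian $1+O(\sqrt t)$. Changing variables gives
$$\int_{B_R}g\ge|B_R|\,(1-CM\rho/R-CM\sqrt t)\ge\tfrac12|B_R|$$
for $C_2$ large and then $c_0$ small. Thus $\int_{B_r}g|h|^{-n-1}\ge c/(M\rho)$.

Next write $g(h)=[U(z+h)-U(z)]-[U(\Phi(z+h))-U(x)]$. By the equation,
$$c_n\,\mathrm{p.v.}\!\int_{B_r}\frac{U(z+h)-U(z)}{|h|^{n+1}}\,dh=\frac{W'(U(z))}\varepsilon+O(M/r).$$
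In the second bracket substitute $\xi=\Phi(z+h)-x$. Then
$$|h|^{-n-1}dh=\kappa\,(1+O(\Lambda|\xi|))\,|\xi|^{-n-1}d\xi .$$
The principal value is unchanged, since the image of $\{|h|<\delta\}$ differs from a ball by a set of measure $O(\delta^{n+1})$. Also
$$\int_{|\xi|<2r}\frac{|U(x+\xi)-U(x)|}{|\xi|^n}\,d\xi\le CML .$$
So the second bracket contributes $\kappa\varepsilon^{-1}W'(U(x))+O(M/r+\Lambda ML)$. Since $W'(U(x))=W'(U(z))$, we obtain
$$\frac c{M\rho}\le(1-\kappa)\frac{W'(U(z))}\varepsilon+\frac{CM\sqrt t+CMLt}\rho .$$
The last term is absorbed when $c_0$ is small. The conclusion follows from $|1-\kappa|\le Kt$ and $tM^2\le c_0$. ∎

The lemma applies to $(x_0,z_0)$ with $v=0$ and $G=t|z'|^2$. For small $c_0$ it gives $|W'(U(z_0))|>\eta$ and $\eta\le Cc_0$. By the hypothesis on $W$, each of the sets $\{W'>\eta\}$ and $\{W'<-\eta\}$ then consists of the integer translates of one open interval.

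The next lemma forces $\kappa=1$ unless the third point coincides with an endpoint.

**Lemma 2.3.** *Let $p_0\in B_{2\rho}(z_0)$ lie on the segment joining a pair of $\mathcal T$ of length at most $\rho$. Then there is $(x,z)\in\mathcal T$, with $|x-z|\le\rho$ and $U(x)=U(z)+1$, for which one of the following holds:*

*(i) $|z-p_0|\le\rho/100$ and $W'(U(z))>\eta$;*

*(ii) $|x-p_0|\le\rho/100$ and $W'(U(x))<-\eta$.*

*Proof.* Minimize
$$|x-p|+|p-z|+\frac{Kt}{2\rho}|p-p_0|^2$$
over $(x,z)\in\mathcal T$ and $p\in\mathbb R^n$. The minimum is at most $\rho$. By (2.1),
$$\frac{Kt}{2\rho}|p-p_0|^2\le\rho-|x-z|\le t\,(3\rho+|p-p_0|),$$
so $|p-p_0|\le\rho/100$.

Suppose that $|x-p|\ge|p-z|$. Then $|x-p|\ge\rho/3$ by (2.2). Taking competitors with $p'-z'=p-z$, we see that Lemma 2.2 applies with
$$v=p-z,\qquad G(z')=\frac{Kt}{2\rho}|z'+v-p_0|^2 .$$
Minimality in $p$ says that $\mathbf e-\nabla G(z)$ is a subgradient of $|\cdot|$ at $p-z$. Thus $\kappa\le1$, with equality if $p\ne z$. Since $\kappa\ne1$, we have $p=z$ and $\kappa<1$, which gives (i).

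If $|x-p|<|p-z|$, reflection gives (ii). ∎

**Lemma 2.4.** *Let $(x,z)\in\mathcal T$ lie in $B_{5\rho}(z_0)$, with $U(x)=U(z)+1$, and let $\mathcal O=B_{0.95\rho}(x)\cap B_{0.95\rho}(z)$. If $W'(U(z))>\eta$, then $W'(U)\le\eta$ on $\mathcal O$. If $W'(U(z))<-\eta$, then $W'(U)\ge-\eta$ on $\mathcal O$.*

*Proof.* By reflection it suffices to prove the first statement. Let $(\alpha,\beta)$ be the component of $\{W'>\eta\}$ containing $U(z)$. By (2.3), $U(x^*)\ge\beta+1$.

Let $\xi\in\mathcal O$. By (2.2), neither $(x^*,\xi)$ nor $(\xi^*,z)$ belongs to $\mathcal T$. Hence
$$\beta<U(\xi)\le U(\xi^*)<U(z)+1<\beta+1 .$$
If $W'(U(\xi))>\eta$, then $U(\xi)$, and so also $U(\xi^*)$, lies in $(\alpha+1,\beta+1)$. This contradicts (2.3). ∎

*Proof of Proposition 2.1.* Suppose that $W'(U(z_0))>\eta$; the other case is symmetric. Let $p_0$ be the midpoint of $x_0$ and $z_0$. By Lemma 2.4, $W'(U)\le\eta$ on $B_{0.4\rho}(p_0)$. So Lemma 2.3 yields a pair $(x_1,z_1)$ satisfying (ii).

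Let $p_1$ be the point of the segment $[z_1,x_1]$ at distance $0.2\rho$ from $x_1$. The ball $B_{0.1\rho}(p_1)$ lies in $B_{0.4\rho}(p_0)$ and in the set $\mathcal O$ of $(x_1,z_1)$. By Lemma 2.4, $|W'(U)|\le\eta$ on this ball. Lemma 2.3, applied to $p_1$, now gives a contradiction. ∎

We record a consequence of odd reflection. Let $u$ be harmonic in $B_R^+$ with oscillation at most $M$. Let $U$ be its trace on $B_R$, extended to $\mathbb R^n$ by a constant in its range. Then
$$|u-\mathcal P_yU|\le CMy/R,\qquad|\nabla(u-\mathcal P_yU)|\le CM/R\qquad\text{in }B_{R/2}^+.\tag{2.4}$$

*Proof of Theorem 1.2.* After a translation and a dilation by 2 we may take $z=0$. Hölder and then Schauder estimates for the Neumann problem at scale $\varepsilon$ give $|\nabla u|\le CM/\varepsilon$ on $B_1$. By (2.4), the extended trace satisfies the hypotheses of Proposition 2.1 with $CM$ in place of $M$. ∎

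## 3. Some basic estimates

Let $Y$ be a compactly supported $C^1$ field tangent to the wall. Multiplying (1.1) by $Y\cdot\nabla u$ gives the Pohozaev identity
$$\int\Big(\tfrac12|\nabla u|^2\operatorname{div}Y-\nabla u\cdot DY\,\nabla u\Big)dX+\int\operatorname{div}_xY\,d\nu=0.\tag{3.1}$$
We write $u_i=\partial_{x_i}u$. The fields $\varphi\,\mathbf e_i$ with $i\le n$, and $y\varphi\,\mathbf e_y$, give
$$\int\partial_i\varphi\,de=\int u_i\nabla u\cdot\nabla\varphi\,dX,\tag{3.2}$$
$$\int\varphi\,(|\nabla_xu|^2-u_y^2)\,dX=\int y\,(2u_y\nabla u\cdot\nabla\varphi-|\nabla u|^2\varphi_y)\,dX.\tag{3.3}$$
Radial fields give the monotonicity formula for $\Theta(a,r)=r^{-m}e(B_r^+(a))$:
$$\Theta(a,R)-\Theta(a,r)=\int_{B_R^+(a)\setminus B_r^+(a)}\frac{|(X-a)\cdot\nabla u|^2}{|X-a|^{m+2}}\,dX+\int_r^R\frac{\nu(B_s(a))}{s^{m+1}}\,ds.\tag{3.4}$$

Call a solution *tame* in $B_R^+(a)$ if its oscillation there is at most 2, and any two of its values on $B_R(a)$ differ by less than 1. The rescaling $u(a+rX)$ preserves tameness and $\Theta$, and replaces $\varepsilon$ by $\varepsilon/r$.

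**Lemma 3.1.** *Assume (1.2), and let $K\subset B_2$ be compact. For small $\varepsilon$, the solution is tame in $B^+_{L^{-9}}(a)$ for every $a\in K$.*

*Proof.* By (3.4), $\Theta(a,r)\le CL$ near $K$. Interior estimates give $|\nabla u|\le C\sqrt L/y$. Neumann estimates give $\operatorname{osc}_{B_\varepsilon^+(a)}u\le C\sqrt L$. So the oscillation near $K$ is at most $CL^{3/2}$.

By Theorem 1.2, values on $B_{cL^{-7}}(a)$ differ by less than 1. Now apply (2.4) on this ball. ∎

**Lemma 3.2.** *Let $u$ be tame in $B_R^+(x)$, where $R\ge\varepsilon$, and put $\delta(x,y)=\min\{R,\varepsilon+y+\operatorname{dist}(x,S)\}$. For $0\le y\le R/2$,*
$$|\nabla u(x,y)|\le\frac C{\delta(x,y)},\qquad\frac{W(u(x,0))}\varepsilon\le\frac{C\varepsilon}{\delta(x,0)^2}.$$

*Proof.* Standard estimates give $|\nabla u|\le C/(\varepsilon+y)$. It remains to treat the case where $B_s(x)$ misses $S$, with $C(\varepsilon+y)\le s\le R$. Take $x=0$, and subtract an integer so that $|u|<\delta_0$ on $B_s$. There $u_y=bu/\varepsilon$, with $b\ge c>0$.

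The harmonic function
$$\psi=3\Big[\frac{|x|^2-ny^2}{s^2}+(n+1)\frac{y+\varepsilon/c}s\Big]$$
is at least 3 on the hemisphere, and $\psi_y\le c\psi/\varepsilon$ on the wall. By comparison, $|u|\le\psi$. Using all centers in $B_{s/2}$, we get $|u|\le C(y+\varepsilon)/s$ in $B_{s/2}^+$. The claims follow from interior estimates, and from Schauder estimates for the Robin problem at scale $\varepsilon$. ∎

## 4. η-compactness

Choose a maximal $\varepsilon$-separated subset $\{a_i\}$ of $S$, and set $\gamma=\varepsilon^m\sum_i\delta_{a_i}$. This measure records the area of the vortex set.

**Proposition 4.1 (η-compactness).** *There are $\eta,c,C>0$ such that the following holds. Let $r\ge\varepsilon$, let $u$ be tame in $B_{100r}^+(a)$, and put $\ell=1+\ln(r/\varepsilon)$.*

*(a) If $\Theta(a,r)\le\eta\ell$, then $a\notin S$.*

*(b) If $a\in S$, then $\gamma(B_r(a))\ge cr^m$.*

*(c) $\gamma(B_r(a))\le Cr^m(\Theta(a,4r)/\ell)^2$.*

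Fix a smooth $F$ with $F(s+1)=F(s)+1$ and $F=0$ on $[-\delta_0,\delta_0]$. Let $w=F(u(\cdot,0))$, and let $\tilde w(\cdot,y)$ be the mollification of $w$ at radius $y$. Then $\nabla w$ vanishes off $S$, and $|u-w|^2\le CW(u)$ on the wall.

In a tame region the gradient bound gives $\nu(B_{\varepsilon/2}(a))\ge c\varepsilon^m$ for $a\in S$. Consequently,
$$\gamma(B_r(x))\le C\nu(B_{r+\varepsilon}(x)),\qquad\frac{|S\cap B_r(x)|}\varepsilon+\int_{B_r(x)}|\nabla w|\le C\gamma(B_{r+\varepsilon}(x)).\tag{4.1}$$

The proposition depends on the following estimate.

**Lemma 4.2.** *Under the hypotheses of Proposition 4.1,*
$$\Theta(a,r)\le C\frac{\gamma(B_{6r}(a))}{r^m}\min\{\ell,\,1+\Theta(a,20r)\}+\frac C{r^{n+1}}\int_{B_{2r}^+(a)}|u-\tilde w|^2 .$$

*Proof.* Test (1.1) with $\zeta^2(u-\tilde w)$, where $\zeta$ is a cutoff between $B_r^+(a)$ and $B_{2r}^+(a)$. Off $S$ we have $W'(u)(u-w)\ge cW(u)$. Using (4.1) on $S$, we find
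$$e(B_r^+(a))\le C\gamma(B_{3r}(a))+C\int_{B_{2r}^+(a)}\big(|\nabla\tilde w|^2+r^{-2}|u-\tilde w|^2\big).$$

The heights $y<\varepsilon$ contribute at most $C\gamma(B_{4r}(a))$ to $\int|\nabla\tilde w|^2$. For $y\ge\varepsilon$,
$$|\nabla\tilde w(x,y)|\le C\min\{1/y,\ y^{-n}\gamma(B_{2y}(x))\}.$$
Hence, by Fubini's theorem,
$$\int_{B_{2r}(a)}|\nabla\tilde w(x,y)|^2dx\le C\int_{B_{6r}(a)}\min\{1/y,\ y^{-n}\gamma(B_{4y}(b))\}\,d\gamma(b).$$
Integrate over $\varepsilon<y<2r$. The first alternative gives $C\ell$. By (4.1) and (3.4), the second gives at most $C\Theta(b,10r)\le C\Theta(a,20r)$. ∎

*Proof of Proposition 4.1.* (a) Let $a\in S$, so that $\Theta(a,\varepsilon)\ge c$. It suffices to find $\Lambda$ and $c>0$ such that
$$\Theta(a,\Lambda s)-\Theta(a,s)\ge c$$
whenever $s\ge\varepsilon$ and $u$ is tame in $B^+_{\Lambda s}(a)$.

If this fails, rescaling gives uniformly bounded solutions $u_k$, with $\varepsilon_k\le1$ and $0\in S_k$, tame in $B_k^+$, such that $\Theta_k(0,k)-\Theta_k(0,1)\to0$. By (3.4) and (4.1), $\nu_k$, $\gamma_k$ and $|\nabla w_k|\,dx$ tend to zero locally. Along a subsequence, $w_k$ and $u_k(\cdot,0)$ therefore converge in $L^1_{\rm loc}$ to the same constant. By (2.4), $u_k-\tilde w_k\to0$ in $L^2(B_2^+)$.

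Lemma 4.2 now gives
$$\Theta_k(0,1)\le o(1)\,(1+\Theta_k(0,20))=o(1)\,(1+\Theta_k(0,1)).$$
This contradicts $\Theta_k(0,1)\ge c$.

(b) If $r/\varepsilon$ is bounded, use the maximality of $\{a_i\}$. Otherwise combine (a) with Lemma 4.2 at radius $r/6$, where the last term is bounded.

(c) Write $\Theta=\Theta(a,4r)$ and $\Gamma=\gamma(B_r(a))$. The case $r\le100\varepsilon$ follows from (a). Otherwise let $s\in[\sqrt{\varepsilon r},r]$. By (a) and a packing argument, $S\cap B_r(a)$ splits into at most $C(r/s)^m\Theta/\ell$ sets of diameter less than $s$. The Cauchy–Schwarz inequality gives
$$\int_{B_r(a)}\frac{\gamma(B_s(b))}{s^m}\,d\gamma(b)\ge\frac{c\,\Gamma^2\ell}{r^m\Theta}.$$
Integrate against $ds/s$. The right side gains a factor $c\ell$. By (4.1) and (3.4), the left side becomes at most $C\Gamma\Theta$. This proves (c). ∎

Suppose that $K'$ contains the $R$-neighborhood of $K$, and that $u$ is tame in $B_R^+(a)$ for all $a\in K'$. By (b) and a covering argument,
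$$|\{x\in K:\operatorname{dist}(x,S)<s\}|\le Cs\,\gamma(K')\qquad\text{for }\varepsilon\le s\le R/100 .$$
Summing over dyadic distances gives, for $s\ge\varepsilon$,
$$\int_K\frac{dx}{\min\{R,s+\operatorname{dist}(x,S)\}^2}\le\frac{C\gamma(K')}s+\frac{C|K|}{R^2}.\tag{4.2}$$

## 5. Locating the vortices

**Lemma 5.1.** *Assume (1.2). Let $K,K'\subset B_2$ be compact, with $K\subset\operatorname{int}K'$. For small $\varepsilon$ we have $\gamma(K)+\nu(K)\le C$. Moreover, for $0\le y_1<y_2\le y_0$,*
$$e(K\times[y_1,y_2])\le C\gamma(K')\ln\frac{y_2+\varepsilon}{y_1+\varepsilon}+Cy_2L+C.\tag{5.1}$$
*Here $C$ and $y_0>0$ depend on $K$, $K'$ and $C_0$.*

*Proof.* We first claim that, on compact sets,
$$\gamma(B_r(a))\le Cr^m\qquad\text{for }r\ge\sqrt\varepsilon.\tag{5.2}$$
For $r\le r_*:=L^{-9}/100$ this follows from Lemma 3.1 and Proposition 4.1(c). For larger $r$, Proposition 4.1(a) and (3.4) show that $C(r/r_*)^m$ balls of radius $r_*$ cover $S\cap B_r(a)$, and the claim follows again.

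Lemma 3.2 and (4.2) now give $\nu(K)\le C$, and
$$\int_K|\nabla u(x,y)|^2dx\le\frac{C\gamma(K')}{y+\varepsilon}+CL^{18}\qquad\text{for }y\le\sqrt\varepsilon .$$

Let $y\ge\sqrt\varepsilon$. Let $\bar u$ be the mean of $u$ on $B_2^+$. The function $u-\bar u$ and its trace have $L^2$ norm at most $C\sqrt L$. Take $\chi\in C_c^\infty(\operatorname{int}K')$ equal to 1 near $K$. By odd reflection, $u-\mathcal P_y(\chi(u-\bar u))$ has gradient $O(\sqrt L)$ on $K\times[0,y_0]$.

By Plancherel's theorem, $\int|\nabla\mathcal P_yf|^2dx=2\int|\mathcal P_y\nabla f|^2dx$. We apply this with $f=\chi(u-\bar u)$ and
$$\nabla f=\chi\nabla w+(w-\bar u)\nabla\chi+\nabla(\chi(u-w)).$$
By (5.2), $|\mathcal P_y(\chi\nabla w)|\le C/y$, so the first term contributes at most $C\gamma(K')/y$. The second contributes at most $CL$, and the third at most $C\varepsilon\nu(K')/y^2\le C$. Integrating in $y$ proves (5.1). ∎

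*Proof of Theorem 1.1(a) and (b).* Part (a) is contained in Lemma 5.1.

Along a subsequence, $(u_\varepsilon-\bar u_\varepsilon)/\sqrt L$ converges to a harmonic function $h$, weakly in $H^1$ and smoothly off the wall. Since $w_\varepsilon$ has locally bounded variation, $h$ is constant on the wall. It is therefore smooth up to the wall. We may assume that
$$e_\varepsilon/L\rightharpoonup\tfrac12|\nabla h|^2dX+\mu_0,$$
with $\mu_0$ carried by the wall, and that $S_\varepsilon\to\Sigma$.

By (5.1), $\operatorname{spt}\mu_0\subset\Sigma$. By Proposition 4.1(a) at radius $r_*$ and by (3.4), $\mu_0$ has positive lower $m$-density at every point of $\Sigma$.

Consider the measures $L^{-1}|\nabla_xu_\varepsilon|^2dX$, and attach to each point the hyperplane of $\mathbb R^n$ orthogonal to $\nabla_xu_\varepsilon$. The part of their limit lying over the wall is an $m$-varifold, which we call $\sigma V$.

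The function $h$ satisfies (3.2) and (3.3) with $\nu=0$, because $\nabla_xh=0$ on the wall. Pass to the limit in these identities and subtract those for $h$. Then (3.3) gives $\sigma\|V\|=\mu_0$, and (3.2) says that $V$ is stationary. By Allard's theorem [A1], a stationary varifold with positive lower density almost everywhere is rectifiable. ∎

## 6. Flat scales

We now show that a single vortex is seen at most intermediate scales.

Call a sequence of solutions *admissible* if $\varepsilon_k\to0$, $0\in S_k$, each $u_k$ is tame in $B_{R_k}^+$ with $R_k\to\infty$, and $\Theta_k(0,R_k)\le CL_k$. We subtract integers so that the $u_k$ are bounded.

By Proposition 4.1, Lemma 3.2 and (4.2), the measures $\gamma_k$ and $\nu_k$ are locally bounded. For each ball $B$,
$$\int_B|\nabla u_k(x,y)|^2dx\le\frac{C_B}{y+\varepsilon_k}\qquad(y\le1).\tag{6.1}$$
Along a subsequence, $S_k\to\Sigma$, $e_k/L_k\rightharpoonup\mu$ with $\operatorname{spt}\mu=\Sigma$, and $u_k$ converges to a bounded harmonic function $v$. Away from $\Sigma$, the gradients are locally bounded and $\nu_k\to0$.

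Define
$$I(a,R)=\int_{B_R^+(a)}\frac{|(X-a)\cdot\nabla u|^2}{|X-a|^{m+1}}\,dX .$$
An admissible sequence is *flat* if
$$\limsup_k\int_{B_j}I_k(a,j)\,d\gamma_k(a)<\infty\qquad\text{for every }j\in\mathbb N .$$

**Proposition 6.1.** *For a flat sequence, every subsequential limit is $\mu=\sigma\mathcal H^m\llcorner\Pi$, where $\Pi=\Sigma$ is a hyperplane of $\mathbb R^n$.*

The proof takes three lemmas. For a unit vector $\mathbf n\in\mathbb R^n$, define the measure
$$q^{\mathbf n}=\big(|\nabla_xu|^2-(\mathbf n\cdot\nabla_xu)^2\big)dX+\nu .$$
It is not divided by $L$.

**Lemma 6.2.** *Along a subsequence of a flat sequence, there are a hyperplane $\Pi$ with unit normal $\mathbf n_\Pi$, a number $\theta_0>0$, and $d\in\{0,\pm1\}$, such that:*

*(i) $\mu=\theta_0\mathcal H^m\llcorner\Pi$, and $L_k^{-1}\nabla_xu_k\otimes\nabla_xu_k\,dX\rightharpoonup\mathbf n_\Pi\otimes\mathbf n_\Pi\,\mu$. Up to an integer, $v$ is $d/\pi$ times the angle around $\Pi$.*

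*(ii) For all unit vectors $\mathbf n_k$ and every half-ball $B^+$,*
$$\liminf_kq_k^{\mathbf n_k}(B^+)\ge\sigma d^2\,\mathcal H^m(\Pi\cap B^+).$$

*(iii) For each $\delta>0$ there are unit vectors $\mathbf n_k$ and a half-ball $B^+$ centered on $\Pi$ such that*
$$\limsup_kq_k^{\mathbf n_k}(B^+)\le(\sigma d^2+\delta)\,\mathcal H^m(\Pi\cap B^+).$$

*Proof.* We drop the index $k$ and pass freely to subsequences.

*Step 1: the plane.* By Chebyshev's inequality, there are constants $C_j$ and integers $j_k\to\infty$ such that at least half of $\gamma(B_1)\ge c$ is carried by points satisfying $I(a,j)\le C_j$ for all $j\le j_k$. By Proposition 4.1(c), for large $k$ the $\delta$-neighborhood in $B_1$ of an affine subspace of dimension less than $m$ has $\gamma$-measure at most $C\delta$. So we can choose $m+1$ such points $a_0,\dots,a_m$ that are uniformly affinely independent.

After rigid motions, which we may assume converge, $a_0=0$ and these points span $\Pi=\{x_n=0\}$. Write $x=(x',x_n)$, $Z=(x_n,y)$ and $\xi=x_nu_n+yu_y$. Subtracting the functions $(X-a_i)\cdot\nabla u$ from one another shows that
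$$\nabla'u\ \text{ and }\ \xi\ \text{ are bounded in }L^2_{\rm loc}.\tag{6.2}$$
By (3.3), (6.1) and (6.2), for every test function $\varphi$,
$$\int\varphi\,de=\int\varphi\,u_n^2\,dX+O(1).\tag{6.3}$$
Thus $L^{-1}u_n^2\,dX\rightharpoonup\mu$. Since $|yu_y|\le C$, the function $x_nu_n$ is bounded in $L^2_{\rm loc}$, so $\mu$ is carried by $\Pi$. By (3.2) with $i\le m$, $\mu$ is invariant under translations along $\Pi$.

Hence $\mu=\theta_0\mathcal H^m\llcorner\Pi$, with $\theta_0>0$ because $0\in\Sigma$. The trace of $v$ is an integer on each side of $\Pi$. These two integers differ by at most 1, **by tameness**. This proves (i).

*Step 2: the height function.* Partition $\Pi$ into dyadic cubes $Q$ of small side $\kappa$. For large $k$, Proposition 4.1(b) gives $\gamma(Q\times(-\kappa,\kappa))\ge c\kappa^m$. Choose a point $a_Q\in S\cap(Q\times(-\kappa,\kappa))$ at which $I(\cdot,1)$ is at most its $\gamma$-average on that set, and let $h_Q$ be its last coordinate. We have
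$$\xi-h_Qu_n=(X-a_Q)\cdot\nabla u-(x'-a_Q')\cdot\nabla'u .$$
Summing over the cubes in a bounded region, and using flatness and (6.2), gives
$$\sum_Q\int_{Q\times\{|Z|<\kappa\}}|\xi-h_Qu_n|^2\le C\kappa^{m+1}\sum_QI(a_Q,1)+C\kappa^2\le C\kappa .$$
By (i) and (6.2), the numbers $\sqrt L\,h_Q$ are bounded. Their limits define a step function $g^\kappa(x')$.

On $\{|Z|\ge\kappa\}$, both $\xi$ and $L^{-1/2}u_n$ tend to zero in $L^2_{\rm loc}$, since $Z\cdot\nabla v=0$. So on bounded sets
$$\limsup_k\int|\xi-g^\kappa L^{-1/2}u_n|^2\le C\kappa.\tag{6.4}$$
Comparing two values of $\kappa$ shows that $g^\kappa\to g$ in $L^2_{\rm loc}(\Pi)$.

Suppose that $f_k$ is bounded in $L^2_{\rm loc}$ and that $L^{-1/2}u_nf_k\,dX$ converges. By the Cauchy–Schwarz inequality, the limit has a density $\Gamma\in L^2_{\rm loc}(\Pi)$, and no mass concentrates over the faces of the cubes. Then (6.4) gives $\xi f_k\,dX\rightharpoonup g\Gamma$.

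We apply this to $f_k=\nabla'u$ and to $f_k=L^{-1/2}u_n$. Let $J$ be the limit of $L^{-1/2}u_n\nabla'u\,dX$. Using (6.1) and (6.3) in the second case, we obtain
$$\xi\,\nabla'u\,dX\rightharpoonup gJ,\qquad L^{-1/2}x_n\,e\rightharpoonup\theta_0g.\tag{6.5}$$

*Step 3: three Pohozaev identities.* Let $\phi(x')$ be a test function, and let $\zeta(|Z|)$ be a cutoff equal to 1 near 0. Terms containing $\nabla\zeta$ are bounded.

In (3.2) take $i=n$ and $\varphi=\phi\zeta$, and divide by $\sqrt L$. This gives $\operatorname{div}J=0$. Next take $i\le m$ and $\varphi=x_n\phi\zeta$, and divide by $\sqrt L$. By (6.5), $J=-\theta_0\nabla g$. Hence $g$ is harmonic.

Finally take $Y=\phi\zeta\,(0,Z)$ in (3.1):
$$\int\phi\zeta\,dq^{\mathbf e_n}=\int\zeta\,\xi\,\nabla\phi\cdot\nabla'u-\int\phi\,\zeta'\Big(\tfrac12|Z||\nabla u|^2-\frac{\xi^2}{|Z|}\Big)-\int\phi\,|Z|\,\zeta'\,d\nu .$$
The last term tends to zero. Since $|\nabla v|=|d|/(\pi|Z|)$, the middle term, including its sign, tends to $\sigma d^2\int\phi$. By (6.5), the first term tends to
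$$-\theta_0\int g\,\nabla g\cdot\nabla\phi=\theta_0\int\phi\,|\nabla g|^2 .$$
Away from $\Pi$ we have $q^{\mathbf e_n}\to0$. Therefore
$$q^{\mathbf e_n}\rightharpoonup(\sigma d^2+\theta_0|\nabla g|^2)\,\mathcal H^m\llcorner\Pi .$$

*Step 4: tilting.* Suppose that $\mathbf n_k$ is parallel to $(-L^{-1/2}b_k,1)$, with $b_k\to b$. Then
$$|\nabla_xu|^2-(\mathbf n_k\cdot\nabla_xu)^2=(1+O(L^{-1}))\,|\nabla'u+L^{-1/2}b_ku_n|^2 .$$
Expanding the square gives
$$q^{\mathbf n_k}\rightharpoonup(\sigma d^2+\theta_0|\nabla g-b|^2)\,\mathcal H^m\llcorner\Pi .$$
If instead $\sqrt L\,\operatorname{dist}(\mathbf n_k,\{\pm\mathbf e_n\})\to\infty$, then (i) and (6.2) show that $q^{\mathbf n_k}(B^+)\to\infty$ whenever $B^+$ meets $\Pi$. This proves (ii). For (iii), take $b=\nabla g(0)$ and a small half-ball. ∎

To measure flatness at the point $a$ and scale $r$, put
$$\mathcal I(a,r)=\sum_{j\le L}2^{-j}r^{-m-1}\int_{B_{jr}(a)}I(b,jr)\,d\gamma(b).$$

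**Lemma 6.3.** *Let $u_k$ either satisfy (1.2) with $\varepsilon_k\to0$, or be admissible. Let $K$ be a compact subset of the wall, contained in $B_2$ in the first case, and let $0<\tau<1/4$. For large $k$,*
$$\int_{\varepsilon^{1-\tau}}^{\varepsilon^\tau}\int_K\mathcal I(a,r)\,d\gamma(a)\,\frac{dr}r\le C_\tau L .$$
*If $a_k\in S_k\cap K$, $r_k\in[\varepsilon_k^{1-\tau},\varepsilon_k^\tau]$, and $\mathcal I(a_k,r_k)$ is bounded, then the rescalings $u_k(a_k+r_kX)$ form a flat sequence.*

*Proof.* In both cases, $u$ is tame in $B^+_{\varepsilon^{\tau/2}}(a)$ and $\Theta(a,\varepsilon^{\tau/2})\le CL$ for $a$ near $K$. Proposition 4.1(c) gives $\gamma(B_{jr}(b))\le C_\tau(jr)^m$ in the range considered. By (3.4),
$$\int_0^{\varepsilon^\tau}I(b,jr)\,\frac{dr}{r^2}\le j\,\Theta(b,j\varepsilon^\tau)\le CjL .$$
The estimate follows from Fubini's theorem, since $\gamma$ is locally bounded. The second assertion follows by scaling, because $\ln(r_k/\varepsilon_k)\ge\tau L_k$. ∎

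**Lemma 6.4.** *Let $u_k$ be admissible, with limit $\mu$. For all unit vectors $\mathbf n_k$, and every compact subset $K$ of the wall contained in a half-ball $B^+$,*
$$\mu(K)\le\liminf_kq_k^{\mathbf n_k}(B^+).$$

*Proof.* Write $q=q_k^{\mathbf n_k}$. Let $K'\subset B^+$ be a compact neighborhood of $K$ in the wall, and set $\alpha_r=\frac r2|\nabla u(x,r)|^2dx$. By (6.1),
$$e(K'\times[0,1))\le\int_{\varepsilon^{1-\tau}}^{\varepsilon^\tau}\alpha_r(K')\,\frac{dr}r+C\tau L+C.\tag{6.6}$$

Fix large $\Lambda$ and $H$. For $r$ in this range, let
$$A_r=\{x\in K':\ r|\nabla u(x,r)|\ge1/\Lambda\}.$$
By Lemma 3.2 and (4.2), $\alpha_r(K'\setminus A_r)\le C/\Lambda+o(1)$, and $A_r$ lies within distance $C\Lambda r$ of $S$.

Let $A_r'$ consist of the points of $A_r$ within $2C\Lambda r$ of some $a\in S$ with $\mathcal I(a,r)\le H$. Proposition 4.1(b) and a covering argument give
$$\alpha_r(A_r\setminus A_r')\le C\Lambda\,\gamma(\{a\text{ near }K':\ \mathcal I(a,r)>H\}).$$
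By Lemma 6.3, this part contributes at most $C_\tau\Lambda L/H$ to (6.6).

Given $\delta>0$, fix $R$ large in terms of $\Lambda$ and $\delta$. We claim that for large $k$, all $r$ in the range, all $x\in A_r'$ and all $z\in B_{Rr}(x)$,
$$q(B_{Rr}^+(x))\ge(1-\delta)\,\sigma\omega_m(Rr)^m,\qquad\alpha_r(B_{Rr}(z))\le(1+\delta)\,\sigma\omega_m(Rr)^m .$$
Indeed, a sequence of counterexamples rescales to a flat sequence, by Lemma 6.3. Its plane passes within $2C\Lambda$ of the rescaled point $x$, and $|d|=1$ by the definition of $A_r$. The first inequality then follows from Lemma 6.2(ii). The second follows from Lemma 6.2(i), since
$$\tfrac12\int|\nabla v(x',x_n,1)|^2dx_n=\sigma .$$

Integrate the first inequality against $\alpha_r$ over $A_r'$, and use Fubini's theorem and the second inequality. We obtain
$$(1-\delta)\,\alpha_r(A_r')\le(1+\delta)\,q(B^+).$$
Insert these bounds in (6.6), divide by $L$, and let $k\to\infty$. Then let $\delta\to0$, $H\to\infty$, $\Lambda\to\infty$ and $\tau\to0$, in this order. ∎

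*Proof of Proposition 6.1.* Lemmas 6.2(iii) and 6.4 give $0<\theta_0\le\sigma d^2$. So $|d|=1$ and $\theta_0\le\sigma$.

For the reverse inequality we use the planar lower bound of [ABS1, ABS2]. It states that, for a double-well potential with wells one unit apart, functions on a half-disc whose traces converge in $L^1$ to a step between the two wells have energy at least $(\sigma-o(1))|\ln\varepsilon|$.

Truncate $u_k$ between the two boundary values of $v$, which does not increase the energy. Apply the bound on each half-disc orthogonal to $\Pi$. Fatou's lemma gives $\theta_0\ge\sigma$. ∎

## 7. Counting the vortices

It remains to prove Theorem 1.1(c). At $\|V\|$-almost every point, $V$ has a tangent plane with some multiplicity $\theta>0$. We blow up at such a point. The energy bound is preserved by (3.4), and the contribution of $h$ disappears.

A diagonal argument gives solutions $u_k$ satisfying (1.2), with $\varepsilon_k\to0$, such that
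$$e_k/L_k\rightharpoonup\sigma\theta\,\mathcal H^m\llcorner\{x_n=0\},\qquad\int_{B_2^+}|\nabla'u_k|^2=o(L_k).\tag{7.1}$$
By part (b), $S_k$ converges to $\{x_n=0\}$. We work in a fixed compact subset of $B_2^+$, write $B'$ for balls in $\mathbb R^m$, and drop the index $k$.

Fix $0<\tau<1/4$. By Lemma 6.3, we can choose $r=r_k\in[\varepsilon^{2\tau},\varepsilon^\tau]$ such that
$$\int\mathcal I(a,r)\,d\gamma(a)\le C_\tau .$$
Let $\psi_r$ be a mollifier on $\mathbb R^m$ supported in $B_r'$. Let $\zeta(Z)$ be a cutoff supported in $\{|Z|<1/2\}$ and equal to 1 near 0. Define
$$f(z')=\frac1L\int\psi_r(z'-x')\,\zeta(Z)\,de .$$

*Step 1: $f\to\sigma\theta$ in measure on $B_1'$.* This is Allard's constancy argument [A2]. By (3.2) and (7.1), $\nabla f=\operatorname{div}A+b$ on $B'_{3/2}$, where $A,b\to0$ in $L^1$. Also $f\rightharpoonup\sigma\theta$ as measures.

Let $\chi\in C_c^\infty(B'_{3/2})$ equal 1 on $B'_1$, and let $\Gamma$ be the fundamental solution of the Laplacian in $\mathbb R^m$. Then
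$$\chi f=D^2\Gamma*(\chi A)+\nabla\Gamma*(f\nabla\chi+\chi b-A\nabla\chi).$$
The first term tends to zero in measure, by the weak $(1,1)$ estimate for singular integrals. The second tends to $\sigma\theta\chi$ in $L^1_{\rm loc}$, by compactness.

*Step 2: the energy far from $S$.* By (5.1) and (7.1), the energy in $\{y\ge r\}$ is at most $C\tau L+o(L)$. By Lemma 3.2 and (4.2), the energy in $\{y<r,\ \operatorname{dist}(X,S)\ge r\}$ is $O(1)$.

Let $f^{\rm far}$ be the contribution of $\{\operatorname{dist}(X,S)\ge r\}$ to $f$. For large $k$, we have $f^{\rm far}\le C\tau$ on at least half of $B_1'$, with $C$ independent of $\tau$.

*Step 3: a good cylinder.* By (5.2) and (7.1), the function
$$T(a)=r^{-m}L^{-1}\int_{B_r^+(a)}|\nabla'u|^2$$
satisfies $\int T\,d\gamma\to0$. Choose $\delta_k\to0$ so slowly that $\gamma(\{T>\delta_k\})\to0$. Call $a\in S$ *good* if $\mathcal I(a,r)\le H$ and $T(a)\le\delta_k$. The remaining points have $\gamma$-measure at most $C_\tau/H+o(1)$.

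For $z'\in B_1'$, let
$$\mathcal S(z')=\{a\in S:\ |a'-z'|<2r,\ |a_n|<1\}.$$
By Proposition 4.1(b) and a covering argument, for all $z'$ outside a set of measure $C_\tau/H+o(1)$, every point of $\mathcal S(z')$ is within $r$ of a good point.

Fix $H$ large. We can then choose $z'=z_k'$ with this property, and with
$$f(z')\to\sigma\theta,\qquad f^{\rm far}(z')\le C\tau .$$

*Step 4: the count.* Let $a^1,\dots,a^N$ be a maximal $10r$-separated subset of $\mathcal S(z')$. Rescale by $r$ around any sequence of these points. By Lemma 6.3 and Proposition 6.1, the vortex sets converge to a plane, and the energy divided by $\ln(r/\varepsilon)$ converges to $\sigma$ times its area measure. Since $T\to0$ at a nearby good point, Lemma 6.2(i) shows that the plane is $\{x_n=0\}$. As the sequence was arbitrary, these statements are uniform in $i$.

The projections of the $a^i$ to $\mathbb R^m$ lie within $4r$ of each other. It follows that $|a^i-a^j|/r\to\infty$ for $i\ne j$.

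The half-balls $B_{11r}^+(a^i)$ are therefore disjoint. They contain every point that contributes to $f(z')-f^{\rm far}(z')$, and each contributes
$$\sigma\,\frac{\ln(r/\varepsilon)}L+o(1),\qquad\text{where }1-2\tau\le\frac{\ln(r/\varepsilon)}L\le1 .$$
So $N$ is bounded, and constant along a subsequence. Passing to the limit gives
$$(1-2\tau)N\le\theta\le N+C\tau .$$
Hence $\operatorname{dist}(\theta,\mathbb Z)\le C(1+\theta)\tau$. Letting $\tau\to0$ shows that $\theta$ is an integer, which finishes the proof of Theorem 1.1. ∎
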